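\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\rl}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\JJ}{\mathcal J}
\newcommand{\bg}{\mathbf g}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\scal}{Scal}

\begin{document}

\title{\bfseries{Rigidity for the Gibbons-Hull inequality.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

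\begin{abstract}
We determine the equality case of the positive mass theorem with charge in dimension $3+1$. Charged matter and trapped boundaries are allowed, the slice need not be maximal, and nothing is assumed about its other ends beyond completeness. Data whose mass equals their nonzero charge always come from a static Majumdar-Papapetrou spacetime. Its potential is generated by a positive measure and its black holes form a compact totally disconnected subset of $\rl^3$, which may be a Cantor set.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction.}

An isolated gravitating system cannot carry more charge than mass, provided its matter obeys the same bound pointwise. This was discovered by G. Gibbons and C. Hull \cite{GH} and extended to black holes in \cite{GHHP}. The analysis was completed in \cite{Her,BC}. We recall the result in the form given in \cite[Theorem 2.1]{CRT}. The word ``admissible'' is explained in Definition \ref{adm}. It means that the data are complete, have a compact weakly trapped boundary (possibly empty), contain an asymptotically flat end and obey the charged dominant energy condition.

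\begin{thm}\label{thmGH}\cite{GH,GHHP,BC,CRT}
The ADM energy $m$, the momentum $p$ and the charges $Q_E$, $Q_B$ of an admissible initial data set satisfy
$$
m \geq \sqrt{\abs{p}^2+Q_E^2+Q_B^2}.
$$
If equality holds, the data carry a super-covariantly constant spinor.
\end{thm}

Which data achieve equality? The classical examples are the slices of the Majumdar-Papapetrou spacetimes, where extremal black holes stay at rest because attraction and repulsion cancel. Locally, there are many more. P. Tod \cite{Tod} showed that the spinor yields a causal Killing field and that, where this field is timelike, the metric belongs to the Israel-Wilson-Perj\'es family. These metrics depend on a \emph{complex} potential on a piece of $\rl^3$ and they rotate unless its phase is constant. Since the work of J. Hartle and S. Hawking \cite{HH}, the rotating ones have been expected to be singular.

P. Chru\'sciel, H. Reall and P. Tod \cite{CRT} confirmed this in electrovacuum, either when the Killing field is timelike off the horizon or when the slice is maximal with finitely many weakly cylindrical ends. They also state, as an unproved expectation, that solutions with charged matter and no magnetic current are static \cite[\S 2.1]{CRT}. M. Khuri and G. Weinstein \cite{KW} conjectured that maximality is unnecessary. The closest result to ours is the recent theorem of S. Hirsch and Y. Zhang \cite{HZ}. It removes maximality for data with asymptotically flat and cylindrical ends, and its conclusion is a standard Majumdar-Papapetrou spacetime, whose potential is harmonic with finitely many poles. For time-symmetric data, see also \cite{McC,Rau}.

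Theorem \ref{thmGH} covers much more than this. It allows charged matter, and its other ends may be infinitely many and have any geometry. In both directions there are extremal data outside the standard family (section 1). Our result describes the equality case in the full generality of the inequality.

\begin{thm}\label{main}
Suppose an admissible initial data set with $(Q_E,Q_B)\neq(0,0)$ achieves equality in Theorem \ref{thmGH}. Then, up to a duality rotation, its interior is a spacelike graph over $\rl^3\backslash C$ in the static spacetime
$$
\bg=U^{-2}dt^2-U^2dx^2,\qquad F=d(U^{-1})\wedge dt,\qquad U=1+\int\frac{d\mm(y)}{\abs{x-y}}.
$$
Here $\mm$ is a positive measure, $C$ is a compact totally disconnected set of zero capacity, and $U^2dx^2$ is complete on $\rl^3\backslash C$.
\end{thm}

In particular, the expectation of \cite{CRT} is correct for such data, even if magnetic currents are permitted. When the charges vanish, Theorem \ref{thmGH} is the ordinary positive mass theorem and we have nothing to add.

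The plan of the proof parallels V. Minerbe's classification of ALF gravitational instantons of cyclic type \cite{Min}. There, three coordinates at infinity are extended to harmonic functions, a Bochner argument shows they are tied to a single Killing field, and the metric is read from the resulting map to $\rl^3$ and from a potential on its image. Here the Killing field and the three functions come from the spinor, as in \cite{Tod,CRT}. But two facts that drive the Riemannian argument are missing. First, the map to $\rl^3$ is not known to be proper, and it might degenerate along curves or surfaces. We replace properness by a consequence of the focusing of light: the Killing field has finite flux through the part of the slice that communicates with infinity. Second, the potential is complex, so no B\^ocher theorem applies. Instead, an elliptic equation selects a best representative for the rotation one-form, and a Bochner formula then forces the rotation to vanish.

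Several other ideas have predecessors. The injectivity of our map is a Lorentzian relative of the theorem of R. Schoen and S.-T. Yau on developing maps \cite{SY}, and its proof combines the argument behind topological censorship \cite{FSW} with extremal length \cite{Fu}. Proving staticity on a preferred slice goes back to \cite{SW} and is also done in \cite{CRT}, in both cases with maximal slices. The variational problem we use instead is in the spirit of L. C. Evans' approach to weak KAM theory \cite{Ev}.

Section 1 presents the examples. Section 2 extracts a stationary spacetime from the spinor. Section 3 shows that the three functions are global coordinates. Section 4 removes the rotation and ends with the classification.

\section{Majumdar-Papapetrou metrics.}

\begin{defn}\label{MP}
A Majumdar-Papapetrou potential is a function
$$U=1+\int\abs{x-y}^{-1}d\mm(y),$$
with $\mm$ a nonnegative measure on $\rl^3$, together with a compact set $C$ of zero Newtonian capacity, such that $U$ is smooth outside $C$, tends to $1$ at infinity, and makes $U^2dx^2$ complete on $\rl^3\backslash C$.
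\end{defn}

The associated spacetime is the one written in Theorem \ref{main}. Its slice $t=0$ has metric $U^2dx^2$, vanishing second fundamental form, and electric field $E=-\nabla\log U$ for a suitable sign convention. One computes
$$
\scal-2\abs{E}^2=-4U^{-3}\Delta U=4\dvg E\geq0 .
$$
So the matter is a dust whose charge density equals its mass density. If $\mm$ has compact support, the slice is admissible and $m=Q_E=\mm(\rl^3)$.

A finite sum of point masses gives the standard spacetimes. A smooth measure, with $C=\emptyset$, gives a star. For a third example, take a Cantor set $C\subset\rl$ whose $n$-th generation consists of $2^n$ intervals of length $r_n=\exp(-2^{n+1})$, and let $\mm$ give mass $2^{-n}$ to each of them. At distance $d\geq r_n$ from $C$ we have $U\geq2^{-n-1}/d$. So a path tending to $C$ has length at least $\sum_{n\geq n_0}2^{-n-1}\log(r_{n-1}/r_n)=\infty$, for some $n_0$. This electrovacuum slice has uncountably many ends.

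\begin{lem}\label{disc}
In Definition \ref{MP}, the set $C$ is totally disconnected.
\end{lem}

\proof
A Newtonian potential is locally in $L^{5/2}$, and $C$ has measure zero. Hence, on almost every plane $\Pi$ parallel to a given one, $U$ is locally in $L^{5/2}$ and $C\cap\Pi$ has zero area. Suppose $y\in C\cap\Pi$. By H\"older's inequality in polar coordinates, almost every unit segment of $\Pi$ starting at $y$ has finite length for $U^2dx^2$, and it is not contained in $C$. This contradicts completeness. So every coordinate function maps $C$ to a null set.
\endproof

\section{A Killing field and three functions.}

\subsection{The spinor.}

We keep the conventions of \cite{CRT,PR}. In particular, spacetimes have signature $(+,-,-,-)$.

\begin{defn}\label{adm}
A smooth initial data set $(\Sigma,g,k,E,B)$, with $\Sigma$ a connected oriented three-manifold, is admissible if the following conditions hold.
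\begin{enumerate}
\item $(\Sigma,g)$ is complete. Its boundary is compact and satisfies $H+\tr_{\partial\Sigma}k\leq0$ or $H-\tr_{\partial\Sigma}k\leq0$, where the mean curvature $H$ refers to the normal pointing into $\Sigma$.
\item One end is diffeomorphic to $\rl^3$ minus a ball, with $g-\delta=\OO_4(r^{-\tau})$ and $k,E,B=\OO_3(r^{-1-\tau})$ for some $\tau>1/2$.
\item The densities defined by $4\pi\sigma_E=\dvg E$, $4\pi\sigma_B=\dvg B$ and
\begin{align*}
16\pi\mu&=\scal-\abs{k}^2+(\tr k)^2-2\abs{E}^2-2\abs{B}^2,\\
16\pi J&=2\dvg(k-(\tr k)g)-4E\times B
\end{align*}
obey $\mu\geq(\abs{J}^2+\sigma_E^2+\sigma_B^2)^{1/2}$. Moreover $\sigma_E$, $\sigma_B$ are integrable and $\mu$ is integrable on the end above.
\end{enumerate}
\end{defn}

Let $n$ be the future unit normal. The pair $(g,k)$ defines a Lorentzian metric $\bg$ and a connection $\nabla$ on $\rl n\oplus T\Sigma$, hence on two-component spinors. The pair $(E,B)$ defines the Maxwell field $F=\mathcal F+\overline{\mathcal F}$, with $\mathcal F_{ab}=\phi_{AB}\epsilon_{A'B'}$. A super-covariantly constant spinor is a pair $(\alpha_A,\beta_A)$ solving
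\begin{equation}\label{susy}
\nabla_{AA'}\alpha_B=-\sqrt2\,\phi_{AB}\bar\beta_{A'},\qquad
\nabla_{AA'}\beta_B=\sqrt2\,\phi_{AB}\bar\alpha_{A'}
\end{equation}
in the directions tangent to $\Sigma$. A nontrivial solution has no zero. It provides the function $V=\alpha_A\beta^A$ and four real covectors:
\begin{gather*}
K_a=\tfrac1{\sqrt2}(\alpha_A\bar\alpha_{A'}+\beta_A\bar\beta_{A'}),\qquad
X^3_a=\tfrac1{\sqrt2}(\alpha_A\bar\alpha_{A'}-\beta_A\bar\beta_{A'}),\\
X^1_a+iX^2_a=\sqrt2\,\alpha_A\bar\beta_{A'} .
\end{gather*}
They satisfy
\begin{equation}\label{fierz}
\bg(K,K)=\abs{V}^2,\quad \bg(K,X^i)=0,\quad \abs{V}^2\bg=K\otimes K-\sum X^i\otimes X^i .
\end{equation}
The vector $K$ is future causal and nonzero. Where $V\neq0$, the frame $(K,X^1,X^2,X^3)$ comes from a spin frame, so its orientation is always the same. The group $SU(2)$ acts on the solutions $(\alpha,\beta)$; it fixes $K$ and $V$ and rotates the $X^i$. A duality rotation multiplies $V$ by a constant phase.

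We need two features of the spinor built in the proof of Theorem \ref{thmGH} (see \cite{GHHP}, \cite[\S 11]{BC} and \cite[Appendix B]{CRT}). It obeys the boundary condition of \cite{GHHP}, which says that $\alpha$ and $\beta$ are both multiples of the spinor of a null normal to $\partial\Sigma$. And it tends to a nonzero constant spinor for which the boundary term at infinity vanishes. This term is the product of $K$ with the ADM four-momentum, plus an expression linear in $(\operatorname{Re}V,\operatorname{Im}V)$. In the situation of Theorem \ref{main} the four-momentum is timelike, so $V$ cannot tend to zero. After scaling, we therefore have:
\begin{equation}\label{hyp}
\abs{V}\to1\ \text{at infinity},\qquad K\ \text{is a null normal along }\partial\Sigma .
\end{equation}
From now on we only use \eqref{susy}, \eqref{hyp}, completeness, the decay on the end and the inequality $\mu\geq0$.

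\subsection{The Killing development.}

Differentiating with \eqref{susy}, one finds
\begin{equation}\label{der}
\nabla_aK_b=\bar V\mathcal F_{ab}+V\overline{\mathcal F}_{ab},\qquad
\nabla_aV=2\mathcal F_{ab}K^b,\qquad \nabla_{[a}X^i_{b]}=0 .
\end{equation}
For now, these hold for tangent directions of differentiation. Write $K=Nn+Y$, with $N>0$ and $Y$ tangent, and endow $\MM=\rl\times\Sigma$ with the metric
$$
\bg=\abs{V}^2dt^2-2Y^\flat dt-g,\qquad \abs{V}^2=N^2-\abs{Y}^2,
$$
so that $K=\partial_t$. We extend $F$, $\alpha$ and $\beta$ to be invariant under $\partial_t$.

\begin{lem}\label{dev}
The slice $t=0$ of $(\MM,\bg,F)$ carries the given data, and \eqref{susy} holds in all directions. There is a smooth function $f\geq0$ such that the stress-energy tensor of $\bg$ is that of $F$ plus $\frac f{4\pi}K\otimes K$. In particular, the null energy condition holds everywhere. Moreover, $fV=0$ wherever $\sigma_E=\sigma_B=0$.
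\end{lem}

\proof
The symmetric tangential part of the first equation in \eqref{der} says that the slice has second fundamental form $k$. Both sides of that equation are now two-forms on $\MM$, and they agree when the first argument is tangent, so they are equal. The invariance of $\alpha$ then reads $\nabla_K\alpha_B=\bar V\phi_{BC}\alpha^C$. This is exactly the contraction of \eqref{susy} with $K^{AA'}$. The same goes for $\beta$, and $K$ is transverse to the slices.

Set $S_{ab}=\Phi_{ab}+3\Lambda\bg_{ab}-2\phi_{AB}\bar\phi_{A'B'}$, which is $4\pi$ times the non-electromagnetic part of the stress-energy tensor, and let $j_a=\nabla_{CA'}\phi^C{}_A$ be the complex current. The Ricci identities \cite[\S 4.9]{PR} applied to \eqref{susy} give
$$
S_a{}^B{}_{B'}\,\alpha_B=\sqrt2\,j_a\bar\beta_{B'},\qquad S_a{}^B{}_{B'}\,\beta_B=-\sqrt2\,j_a\bar\alpha_{B'} .
$$
Consider the pairs $(v,c)$, with $v$ a real vector and $c$ a complex number, such that $v^B{}_{B'}\alpha_B=\sqrt2c\bar\beta_{B'}$ and $v^B{}_{B'}\beta_B=-\sqrt2c\bar\alpha_{B'}$. They form a real vector space containing $(K,V/2)$. Contracting once more with $v$ gives $\bg(v,v)=4\abs{c}^2$, so only the zero pair has $v$ orthogonal to $n$. The space is therefore a line, even where $V=0$. Since $S$ is symmetric, we get $S=fK\otimes K$ and $j=\frac12fVK$. Finally, $fN^2=4\pi\mu$, and $j(n)$ vanishes with $\sigma_E$ and $\sigma_B$.
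\endproof

The one-forms $X^i$ are closed, invariant and vanish on $K$. Locally, $X^i=dx^i$ for three functions $x^i$ on $\Sigma$. On the set $\set{V\neq0}$ they are local coordinates, and with $U=1/V$ we have Tod's formulas (\cite{Tod}, \cite[\S 2.1]{CRT}):
\begin{equation}\label{tod}
\begin{gathered}
\bg=\abs{U}^{-2}(dt+\omega)^2-\abs{U}^2dx^2,\qquad \omega=-\abs{U}^2Y^\flat,\\
\Delta U=-fU,\qquad \curl\omega=\pm2\abs{U}^2\,\nabla\arg U .
\end{gathered}
\end{equation}
In the second line, the operators are those of the flat metric $dx^2$.

\subsection{A better slice.}

Nothing above prevents us from changing the slice, and this disposes of the boundary.

\begin{lem}\label{nobdy}
There is a complete spacelike graph $t=h$ over the interior of $\Sigma$, with $h$ constant outside a neighbourhood of $\partial\Sigma$.
\end{lem}

\proof
Let $s$ be the distance to a boundary component. By \eqref{hyp}, $V=\OO(s)$ and $Y^\flat=\pm Nds+\OO(s)$. Choose $dh=\pm\delta\varphi(s)s^{-2}ds$ with the same sign, where $0\leq\varphi\leq1$ is a cutoff equal to $1$ near $0$, and adjust $h$ by a constant. The induced metric is $g+2Y^\flat dh-\abs{V}^2dh^2$. On a vector $v$, with $\xi=ds(v)/s$, it is at least
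$$
\abs{v}^2+2\delta\varphi N\xi^2-c\delta\varphi\abs{\xi}\abs{v}-c\delta^2\varphi\xi^2\geq\tfrac12\abs{v}^2+\delta\varphi N\xi^2
$$
when $\delta$ is small. So it is positive and complete.
\endproof

We replace $\Sigma$ by this graph and $t$ by $t-h$, keeping the notation. Thus $\Sigma$ is now complete \emph{without boundary}. Put $\nu_i=X^i(n)$. The components of \eqref{fierz} read
\begin{equation}\label{comp}
dx^2=\abs{V}^2g+Y^\flat\otimes Y^\flat,\qquad NY^\flat=-\sum\nu_i\,dx^i,\qquad\abs{\nu}=\abs{Y}.
\end{equation}
Hence the Jacobian of $x=(x^1,x^2,x^3)$ is $N\abs{V}^2$, up to a global sign, and
\begin{equation}\label{volume}
\abs{U}^2dx^1dx^2dx^3=N\,d\vol_g,\qquad g\leq\abs{U}^2dx^2\qquad\text{on }\set{V\neq0}.
\end{equation}
On the closed set $\NN=\set{V=0}$, the differential of $x$ has rank one and its kernel is $Y^\perp$.

\section{The map $x$.}

In this section we pass to the universal cover, still denoted by $\Sigma$, so that $x$ is globally defined. We select one lift of the asymptotically flat end. The spinor has a limit there, so $dx$ tends to an invertible constant matrix. Take $R$ large, and let $\Sigma_\infty=\set{r\geq R}$ and $S=\partial\Sigma_\infty$. Then $U$ is bounded on $\Sigma_\infty$, the map $x$ is injective and proper on $\Sigma_\infty$, and both inward null expansions of $S$, future and past, are negative. Let $\Omega$ be the component of $\Sigma\backslash\NN$ containing $\Sigma_\infty$.

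\subsection{Light rays.}

A \emph{signal} is a Lipschitz curve $c:[0,T]\to\Sigma$ with $c(0)\in S$ and $\abs{\dot c+Y}\leq N$. This means that $t\mapsto(t,c(t))$ is future causal. Let $\Sigma^+$ be the set of endpoints of signals. Reversing time changes $Y$ into $-Y$ and defines $\Sigma^-$; all we prove about $\Sigma^+$ holds for $\Sigma^-$.

A signal can be continued along any compact $C^1$ path that avoids $\NN$, or that satisfies $g(\dot c,Y)<0$: it suffices to travel slowly. In particular, $\Sigma^+$ contains every component of $\Sigma\backslash\NN$ that it meets, and $\Omega\subset\Sigma^+\cap\Sigma^-$.

For $q\in S$, let $\gamma_q(\lambda)=(t_q(\lambda),c_q(\lambda))$ be the future inward null geodesic normal to $\set{0}\times S$ at $q$. We normalize its affine parameter by the conserved quantity $\bg(K,\gamma_q')=1$. Call $(q,\lambda)$ \emph{regular} if $\gamma_q$ is defined on $[0,\lambda]$ and has no focal point before $\lambda$. By Lemma \ref{dev} and Raychaudhuri's equation, there is a constant $\lambda_0$ such that every regular pair has $\lambda\leq\lambda_0$ and relative area element $A(q,\lambda)\leq1$.

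\begin{lem}\label{flux}
Every point of $\Sigma^+\backslash\Sigma_\infty$ is $c_q(\lambda)$ for a regular pair $(q,\lambda)$, and
$$
\int_{\Sigma^+\backslash\Sigma_\infty}N\,d\vol_g\leq\lambda_0\area(S).
$$
\end{lem}

\proof
By restarting a signal at its last visit to $S$, we may assume it does not return to $\Sigma_\infty$. Suppose a signal is the fastest one to its endpoint. Then its lift cannot be deformed into a timelike curve from $\set{0}\times S$, since chronological futures are open. So the lift is a regular segment of some $\gamma_q$ \cite[Theorem 10.51]{ON}.

Along such a segment, $dc/dt=Nu-Y$ with $\abs{u}=1$. The normalization reads $t'N(N-g(Y,u))=1$, where the prime is $d/d\lambda$. Since $\abs{Y}\leq N$,
$$
\abs{c'}^2=t'^2\abs{Nu-Y}^2\leq2t'^2N(N-g(Y,u))=2t'.
$$
By Cauchy-Schwarz, a fastest signal of duration $T$ has length at most $\sqrt{2\lambda_0T}$.

Now fix $T$ and set $d=\sqrt{2\lambda_0T}+1$. The closed $d$-neighbourhood of $S$ is compact. If some signal reached distance $d$ from $S$ within time $T$, Ascoli's theorem would provide one doing so in least time. It would be a fastest signal of length at least $d$, which is impossible. So signals of duration at most $T$ stay in a compact set, and every point of $\Sigma^+\backslash\Sigma_\infty$ is reached by a fastest one.

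The pullback of $Nd\vol_g$ to $\MM$ is $\iota_Kd\vol_\bg$. As $\bg(K,\gamma_q')=1$, its pullback by $(q,\lambda)\mapsto\gamma_q(\lambda)$ is $\pm A\,d\lambda\,dq$. The area formula gives the bound.
\endproof

\subsection{Injectivity.}

\begin{lem}\label{inj}
The map $x$ is injective on $\Omega$, and $(\Sigma^+\cup\Sigma^-)\backslash\NN=\Omega$.
\end{lem}

\proof
Take $p\in(\Sigma^+\cup\Sigma^-)\backslash\NN$ and $y=x(p)$. For $u\in\sph^2$, lift the ray $s\mapsto y+su$ to a curve $c_u$ in $\Sigma\backslash\NN$ starting from $p$, with maximal domain $[0,s_u)$. The map $(s,u)\mapsto c_u(s)$ is injective for $s>0$. So \eqref{volume} and Lemma \ref{flux} give
$$
\int_{\sph^2}\int_{c_u(s)\notin\Sigma_\infty}\abs{U}^2s^2\,ds\,du<\infty .
$$
Since $\abs{\dot c_u}_g\leq\abs{U}$, Cauchy-Schwarz shows that, for almost every $u$, the part of $c_u$ outside $\Sigma_\infty$ has finite length. We only consider such directions.

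If $s_u<\infty$, the whole curve has finite length, so it converges to a point of $\NN$. There $dx$ has rank one, so $u$ is a critical value of $(x-y)/\abs{x-y}$. By Sard's theorem, $s_u=\infty$ for almost every $u$. Then $x(c_u(s))$ is unbounded, so $c_u$ eventually avoids $S$. It cannot remain outside $\Sigma_\infty$, for it would converge. Thus it ends in $\Sigma_\infty$, and $p\in\Omega$.

If two points of $\Omega$ have the same image, choose a direction $u$ suitable for both. The two lifts end in $\Sigma_\infty$, where $x$ is injective. They coincide for large $s$, hence for all $s$.
\endproof

\subsection{The null locus.}

\begin{lem}\label{box}
Every $p\in\partial\Omega$ has a neighbourhood $D\times I$, with $D$ a disc and $I$ an interval, on which a linear combination of the $x^i$ is the coordinate along $I$. Each disc $D\times\set{c}$ either lies in $\Omega$, or lies in $\NN$ and is mapped by $x$ to a point.
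\end{lem}

\proof
After a rigid motion of $\rl^3$, we have $x=0$, $dx^1=dx^2=0$ and $dx^3=\pm Y^\flat$ at $p$. By \eqref{comp}, $\nu_1=\nu_2=0$ at $p$. Choose coordinates $(z,c)\in D\times I$ with $c=x^3$, where $z$ is conformal at $p$ along $c=0$. We may assume $g(\partial_c,Y)\neq0$ throughout. Set $\zeta=x^1+ix^2$.

If $v$ is tangent to a disc $D_c=D\times\set{c}$, the second identity in \eqref{comp} gives $\abs{g(Y,v)}\leq\epsilon\abs{d\zeta(v)}$, where $\epsilon$ is as small as we wish after shrinking the box. The first identity then gives
$$
(1-\epsilon^2)\abs{d\zeta(v)}^2\leq\abs{V}^2\abs{v}^2\leq\abs{d\zeta(v)}^2 .
$$
The Jacobian of $\zeta$ on $D_c$ does not change sign. So, up to conjugation, $\zeta$ is $\kappa$-quasiregular on each $D_c$ with $\kappa<2$, and its differential vanishes exactly on $\NN$.

If $\zeta$ is constant on $D_c$, then $D_c\subset\NN$. Otherwise $\zeta=h\circ\varphi$, with $h$ holomorphic and nonconstant and $\varphi$ a $\kappa$-quasiconformal homeomorphism, whose inverse is locally $1/\kappa$-H\"older \cite[Chapters 3 and 5]{AIM}. If $h'(\varphi(z_0))\neq0$, then $\abs{\zeta(z)-\zeta(z_0)}$ is at least a constant times $\abs{z-z_0}^\kappa$ near $z_0$. As $\zeta$ is smooth and $\kappa<2$, its differential cannot vanish at $z_0$. Thus $D_c\cap\NN$ is discrete and consists of branch points of $\zeta$.

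Some disc $D_{c_0}$ meets $\Omega$, so it lies in $\Omega$ except for a discrete set. A segment $\set{z}\times I$ through a point of $\Omega$ lies in $\Sigma^+\cup\Sigma^-$, because $g(\partial_c,Y)\neq0$. These segments are dense in the box. By Lemma \ref{inj}, every point of the box outside $\NN$ belongs to $\Omega$, and $x$ is injective there. This rules out branch points.
\endproof

\begin{prop}\label{global}
The Killing field is timelike everywhere and the original manifold $\Sigma$ is simply connected. The map $x$ is a diffeomorphism from $\Sigma$ onto the complement of a compact set $C\subset\rl^3$, and $U$ is square integrable on bounded parts of $\rl^3\backslash C$.
\end{prop}

\proof
Suppose $p\in\partial\Omega$ and let $H$ be the component of $p$ in $\partial\Omega\cap x^{-1}(x(p))$. By Lemma \ref{box}, $H$ is a properly embedded surface, with $Y$ as a nonvanishing normal field. We are working in a simply connected manifold, so $H$ separates it, and $\Omega$ lies on one side. Reversing time if needed, we assume $-Y$ points to the other side.

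\emph{The area of $H$ is finite.} Each point of $H$ can be reached from $\Omega$ along a segment $\set{z}\times I$ with $g(\dot c,Y)<0$, so $H\subset\Sigma^+$. The hypersurface $\rl\times H$ is null, with normal $K$. As $\bg(K,\gamma_q')=1$, the rays cross it transversally and always in the same direction, hence at most once. The crossing parameter $\lambda(q)$ is thus a smooth function on an open subset of $S$. The projection $\rl\times H\to H$ preserves lengths, so $q\mapsto c_q(\lambda(q))$ has Jacobian $A(q,\lambda(q))$. By Lemma \ref{flux}, $\area(H)\leq\area(S)$.

\emph{The surface $H$ is flat.} In a box centred on $H$, the half that misses $\Omega$ lies in $\NN$. There, $x$ only depends on $c$. So the image of $dx$ is the same line at all points of $H$, and we take it to be the $x^3$-axis. By \eqref{comp}, $X^1$ and $X^2$ vanish at the points of $H$. Thus $\alpha$ or $\beta$ vanishes along $H$, and by \eqref{susy} the other spinor is parallel along $H$. The holonomy of $\nabla$ along $H$ then consists of null rotations fixing $K$. These act trivially on $K^\perp/K$, which is $TH$ with its Levi-Civita connection.

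A complete flat surface of finite area is compact. As $dx^3\neq0$ along $H$, a neighbourhood of $H$ is foliated by closed level surfaces of $x^3$. On each of them, $dx^1\wedge dx^2$ has integral zero and does not change sign, and it vanishes only where $V=0$. So $V=0$ near $H$, which contradicts $H\subset\partial\Omega$.

Hence $\Omega$ is the whole universal cover. A second lift of the asymptotically flat end would violate Lemma \ref{flux}, so the covering is trivial. The image of $\Sigma_\infty$ contains the exterior of a ball. The remaining assertions follow from Lemmas \ref{flux} and \ref{inj} and from \eqref{volume}.
\endproof

\section{The rotation vanishes.}

We identify $\Sigma$ with $\Omega=\rl^3\backslash C$. From now on, norms, integrals and differential operators are Euclidean, and one-forms are identified with vector fields. Since $\Omega$ is simply connected, $\theta=\pm\arg U$ is a globally defined real function. Put
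$$
w=\abs{U},\qquad a=\nabla\log w,\qquad b=\nabla\theta,\qquad Z_0=w^{-2}\omega .
$$
With the appropriate sign in $\theta$, formulas \eqref{tod} give
\begin{equation}\label{sys}
\curl\omega=2w^2b,\qquad \dvg a=\abs{b}^2-\abs{a}^2-f,\qquad g=w^2\left(dx^2-(Z_0\cdot dx)^2\right),
\end{equation}
and $\abs{Z_0}<1$ because $g$ is Riemannian.

At infinity, $w\to1$ and $Z_0$ tends to a constant vector $Z_\infty$ with $\abs{Z_\infty}<1$. Replace $\omega$ by $\omega-\nabla(\varphi(\abs{x})Z_\infty\cdot x)$, where $\varphi$ increases from $0$ to $1$ far out, with $\abs{x}\varphi'$ small. This change of slice preserves \eqref{sys}, the bound $\abs{Z_0}<1$ and the completeness of $g$. So we may assume $Z_0\to0$. Our goal is to prove that $b=0$.

\subsection{Two Bochner formulas.}

A \emph{gauge} is a vector field $Z=Z_0+w^{-2}\nabla h$. It satisfies
\begin{equation}\label{curlZ}
\curl Z=2(b-a\times Z).
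\end{equation}
Set $\rho=\abs{Z}$ and $e=1-\rho^2$. Equations \eqref{sys} and \eqref{curlZ} give our first formula:
\begin{equation}\label{komar}
\dvg(Z\times b-a)=\KK:=\abs{a-Z\times b}^2+\abs{b}^2-\abs{Z\times b}^2+f .
\end{equation}
Equivalently, $\KK=\abs{a}^2+\abs{b}^2-2b\cdot(a\times Z)+f$. Where $\rho\leq1$, it follows that
\begin{equation}\label{Kdom}
\abs{a-Z\times b}^2+e\abs{b}^2+f\leq\KK,\qquad\abs{\curl Z}^2\leq4\KK .
\end{equation}

Where $Z\neq0$, write $Z=\rho u$. The subscripts $u$ and $\perp$ denote the components along $u$ and orthogonal to $u$. Define
$$
L=(\nabla\log\rho)_\perp,\qquad \Theta=\dvg u+2a_u,\qquad \xi=u\times b,\qquad y=a\times u-\rho^{-1}b_\perp .
$$

\begin{lem}\label{riccati}
$\displaystyle{\dvg(L-\Theta u)\geq\frac{\Theta^2}2-\Theta\dvg u+2\abs{y}^2+\frac{2e}{\rho^2}\abs{b}^2-\frac4\rho L\cdot\xi.}$
\end{lem}

\proof
By \eqref{curlZ}, $\curl u=2b/\rho-2a\times u-L\times u$. Since $\nabla_uu=-u\times\curl u$, we get
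$$
L-\Theta u=(\nabla_uu-u\dvg u)+2\xi/\rho-2a .
$$
Let $P$ be the restriction of $\nabla u$ to the plane $u^\perp$. Its trace is $\dvg u$ and its skew part is determined by $u\cdot\curl u=2b_u/\rho$. Therefore
$$
\dvg(\nabla_uu-u\dvg u)=\tr P^2-(\dvg u)^2\geq-\tfrac12(\dvg u)^2-2b_u^2/\rho^2 .
$$
Next,
$$
\dvg(\xi/\rho)=2\abs{b}^2/\rho^2-2\,b\cdot(a\times u)/\rho-2L\cdot\xi/\rho,
$$
and $-2\dvg a\geq2\abs{a}^2-2\abs{b}^2$. Add these terms and use $2a_u^2-\frac12(\dvg u)^2=\frac12\Theta^2-\Theta\dvg u$.
\endproof

\subsection{A best gauge.}

Fix $\rho_0\in(0,1/4)$. Choose $R_0$ such that $\set{\abs{x}\geq R_0}$ lies in $\Omega$, with $\abs{Z_0}\leq\rho_0/2$ and $w\geq1/2$ there. Let $\Omega_0=\Omega\cap\set{\abs{x}<R_0}$, so that $\int_{\Omega_0}w^2<\infty$. Below, $c$ denotes constants depending only on $\rho_0$, $R_0$ and the data. For functions of $\rho$, \emph{a prime denotes $\rho\,d/d\rho$}. On $[0,1)$, set
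$$
\psi=\left(\frac{(\rho-\rho_0)_+}{1-\rho_0}\right)^3,\qquad G_*=\frac{\psi\rho^2}{e}.
$$
Note that $\psi'\geq\psi$, $G_*'\geq G_*$ and $0\leq1-\psi\leq ce$.

We would like to solve $\dvg(G_*u)=0$. To stay within classical elliptic theory, we regularize this equation. Let $D$ be a relatively compact open subset of $\Omega$. Define $v<v_1<1$ by
$$
1-v=\tfrac12\Big(1-\sup_D\abs{Z_0}\Big),\qquad v_1=\tfrac12(1+v).
$$
Let $G_0$ equal $G_*$ on $[0,v_1]$, continued smoothly so that $G_0/\rho$ is nondecreasing and eventually constant. Let $p(t)=t_+^3/(1+t_+^2)$ and $\Psi(\rho)=\int_0^\rho p(t-v)\,dt$. For $\delta\in(0,1)$ and $\lambda\geq1$, put
$$
G=G_0+\lambda\,p(\rho-v),\qquad \Phi(\rho)=\int_0^\rho\big(G(t)+\delta t\big)\,dt .
$$
We have $G'\geq G$. Our gauge on $D$ is the minimizer of $\int_Dw^2\Phi(\abs{Z})$ over $h\in H^1_0(D)$. The integrand is $C^{3,1}$, and its Hessian in $\nabla h$ lies between two positive constants. So $h$ exists and is $C^3$ inside $D$ \cite{LU}, and
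\begin{equation}\label{EL}
\dvg\big((G+\delta\rho)u\big)=0 .
\end{equation}

The minimal energy $\mathcal E(\lambda)$ is nondecreasing in $\lambda$. It is bounded, since $\Psi(\abs{Z_0})=0$ on $D$. Moreover $\frac\lambda2\int_Dw^2\Psi(\rho)\leq\mathcal E(\lambda)-\mathcal E(\lambda/2)$. Hence $\lambda\int_D\Psi(\rho)\to0$ as $\lambda\to\infty$. Call a function \emph{negligible} if it is bounded by $c_D(\lambda\Psi(\rho)+\delta)$, with $c_D$ independent of $\lambda$ and $\delta$. For fixed $D$, its integral becomes arbitrarily small when we take first $\delta$ small and then $\lambda$ large. Such small quantities are denoted by $o(1)$.

Let $A=\set{\rho\geq v_1}$. Split $G=G_\flat+G_\sharp$, where $G_\flat=G_*$ off $A$ and $G_\flat=0$ on $A$. The derivatives $G_\flat'$, $G_\sharp'$ are taken separately on $A$ and off $A$. On $A$ we have $1+\rho^2\leq c_D\Psi$, so $(1+\rho^2+G)1_A$ is negligible. Off $A$, the inequalities $p\leq t\,dp/dt\leq3p$ give $G_\sharp^2/G_\sharp'\leq8\lambda\Psi$. Thus $G_\sharp^2/G_\sharp'$ is negligible everywhere (we take it to be $0$ where $G_\sharp=0$).

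\begin{lem}\label{first}
If $\delta$ is small, then $\int_DG\,w^2(1-Z_0\cdot u)\leq c$.
\end{lem}

\proof
Testing \eqref{EL} against $h$ gives $\int_D(G+\delta\rho)w^2(\rho-Z_0\cdot u)=0$. The $\delta$-term of the integrand is at least $-\delta w^2$. Where $G_\sharp>0$, we have $\rho\geq v$ and so $\rho-Z_0\cdot u\geq\frac12(1-Z_0\cdot u)$. On $\Omega_0$, we use
$$
G_\flat(\rho-Z_0\cdot u)=G_\flat(1-Z_0\cdot u)-G_\flat(1-\rho)\geq G_\flat(1-Z_0\cdot u)-1 .
$$
Outside $\Omega_0$, we have $\rho-Z_0\cdot u\geq\rho_0/2$ wherever $G>0$. The integral to be estimated is therefore at most $c\,(\int_{\Omega_0}w^2+\delta\int_Dw^2)$.
\endproof

The vector field $\JJ=G(L-\Theta u)$ is $C^1$, since it vanishes where $\rho\leq\rho_0$. With $\hat L=\rho L/e$, define
\begin{multline*}
\QQ=\tfrac12G\Theta^2+\tfrac12G_\sharp'\abs{L}^2\\
+\Big(2\psi\abs{\hat L-\xi}^2+\psi'e\abs{\hat L}^2+2\psi b_u^2+2G_*\abs{y}^2\Big)1_{D\backslash A}.
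\end{multline*}

\begin{lem}\label{bochner}
Up to a negligible function, $\dvg\JJ\geq\QQ$. Moreover $\abs{\JJ}^2\leq cG\QQ$, and the following hold off $A$, for every $\kappa>0$:
\begin{gather}
\psi e\abs{b}^2\leq c\QQ,\qquad\abs{G_\flat L-a}^2\leq c(\QQ+\KK),\label{est1}\\
\big|\abs{a}^2-\abs{b}^2\big|\leq\kappa\QQ+c_\kappa\KK .\label{est2}
\end{gather}
\end{lem}

\proof
Where $\rho>\rho_0$, Lemma \ref{riccati} gives
$$
\dvg\JJ\geq-\Theta\dvg(Gu)+\frac{G\Theta^2}2+\Big[G'\abs{L}^2-\frac{4G}\rho L\cdot\xi+\frac{2Ge}{\rho^2}\abs{b}^2+2G\abs{y}^2\Big].
$$
Equation \eqref{EL} yields $-\dvg(Gu)=\epsilon\dvg u$, where
$$
\epsilon=\delta\rho\,\frac{G'-G}{G'+\delta\rho}\in[0,\delta\rho].
$$
As $\Theta\dvg u\geq-a_u^2$, the first term is at least $-\delta\rho\abs{a}^2$, which is negligible.

The bracket is linear in $G$. Since $(\rho^2/e)'=2\rho^2/e^2$, the contribution of $G_\flat$ is exactly the second line of $\QQ$. The contribution of $G_\sharp$ is at least
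$$
\tfrac12G_\sharp'\abs{L}^2-c\big(G_\sharp^2/G_\sharp'+G1_A\big)\abs{b}^2 .
$$
This proves the first assertion. The second one follows from $G_\flat\abs{L}^2=\psi e\abs{\hat L}^2$ off $A$ and from $G_\sharp\leq G_\sharp'$.

We now work off $A$. The first bound in \eqref{est1} comes from $\abs{b}^2=b_u^2+\abs{\xi}^2$ and $\psi'\geq\psi$. The second one comes from \eqref{Kdom} and
$$
G_\flat L-a=\psi\rho(\hat L-\xi)+(\psi-1)Z\times b+(Z\times b-a).
$$
Where $\rho\leq1/2$, we have $\abs{a}^2+\abs{b}^2\leq2\KK$, which gives \eqref{est2}. Elsewhere, write $W=a-Z\times b$. Then
\begin{gather*}
\abs{a}^2-\abs{b}^2=\abs{W}^2-(\abs{b}^2-\abs{Z\times b}^2)+2W\cdot(Z\times b),\\
W\cdot(Z\times b)=\rho\,y\cdot b+e\abs{\xi}^2 .
\end{gather*}
Since $eG_*$ is bounded below for $\rho\geq1/2$, we have $2\abs{y}\abs{b}\leq\kappa G_*\abs{y}^2+c_\kappa e\abs{b}^2$, and \eqref{est2} follows from \eqref{Kdom}.
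\endproof

\subsection{The flux through the other ends.}

Let $d$ be the $g$-distance to $\set{\abs{x}\geq R_0}$. Let $\chi_j$ be the piecewise affine function of $d$ equal to $1$ for $d\leq j$ and to $0$ for $d\geq2j$. By \eqref{sys}, for every unit vector $u$,
$$
(u\cdot\nabla\chi_j)^2\leq j^{-2}g(u,u)\leq2j^{-2}w^2(1-Z_0\cdot u),\qquad\abs{\nabla\chi_j}\leq w/j .
$$
With Lemma \ref{first} and Proposition \ref{global}, this gives
\begin{equation}\label{cut}
\int\abs{\nabla\chi_j}^2\leq cj^{-2},\qquad\int_DG\,(u\cdot\nabla\chi_j)^2\leq cj^{-2}.
\end{equation}
For $R\geq R_0$, let $\eta_R$ be a radial cutoff equal to $1$ for $\abs{x}\leq R$ and to $0$ for $\abs{x}\geq2R$, with $\abs{\nabla\eta_R}\leq2/R$. Write $\eta=\eta_{R_0}$. Since $g$ is complete, $\chi_j\eta_R$ has compact support in $\Omega$. We always take $D$ to contain this support.

The quantity
$$
F_j=\int\nabla(\chi_j^2)\cdot a
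$$
involves no gauge. The next lemma says it is the only obstruction.

\begin{lem}\label{key}
In the best gauge, $\int\chi_j^2\eta^2\KK1_{D\backslash A}\leq c+o(1)$ and
$$
\tfrac12\int\chi_j^2\eta_R^2\QQ\leq-F_j+cj^{-1}+cR^{-2}+o(1).
$$
\end{lem}

\proof
Multiply \eqref{komar} by $(\chi_j\eta)^2$ and integrate by parts. The terms on $A$ are negligible, and \eqref{Kdom} holds off $A$. Cauchy-Schwarz bounds the first integral by $4\int\abs{\nabla(\chi_j\eta)}^2+o(1)$.

Now let $\chi=\chi_j\eta_R$. Lemma \ref{bochner} gives
$$
\int\chi^2\QQ\leq-2\int\eta_R\nabla\eta_R\cdot\JJ-2\int\chi_j\nabla\chi_j\cdot\JJ+o(1).
$$
By $\abs{\JJ}^2\leq cG\QQ$ and Lemma \ref{first}, the first term on the right is at most $\frac14\int\chi^2\QQ+cR^{-2}$. In the second term, write
$$
\JJ=a-G\Theta u+G_\sharp L+(G_\flat L-a).
$$
The field $a$ contributes $-F_j$. We apply Cauchy-Schwarz to the other three. For $G\Theta u$, we use the second bound in \eqref{cut}. For $G_\sharp L$, the error is $c\,(G_\sharp^2/G_\sharp')\abs{\nabla\chi_j}^2$, which is negligible. For $G_\flat L-a$, which is negligible on $A$, we use \eqref{est1}, the first part of the lemma and the first bound in \eqref{cut}. Together they contribute at most $\frac14\int\chi^2\QQ+cj^{-1}+o(1)$.
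\endproof

\begin{lem}\label{noflux}
$F_j$ tends to zero.
\end{lem}

\proof
For every $C^1$ vector field $W$ on $\Omega$,
\begin{equation}\label{parts}
\int\nabla(\chi_j^2)\cdot W=-\int\chi_j^2\eta^2\dvg W-\int\nabla(\eta^2)\cdot W .
\end{equation}
Let $I_j=\int\chi_j^2\eta^2\big|\abs{a}^2-\abs{b}^2\big|$. Taking $W=a$ and using $f\geq0$, we get $-F_j\leq I_j+c$. Then \eqref{est2} and Lemma \ref{key}, with $R=R_0$, give
$$
I_j\leq2\kappa(I_j+c)+c_\kappa+o(1).
$$
With $\kappa=1/4$, we see that $I_j$ is bounded. So $\abs{a}^2-\abs{b}^2$ is integrable on $\Omega_0$.

We now return to the gauge $Z_0$, for which $\rho<1$ everywhere. As in Lemma \ref{key}, formula \eqref{komar} shows that its function $\KK$ is integrable on $\Omega_0$. By \eqref{Kdom}, $f$ is integrable on $\Omega_0$, while $a-Z_0\times b$ and $\curl Z_0$ are square integrable there. Moreover,
$$
\dvg(Z_0\times b)=b\cdot\curl Z_0=\KK-f-(\abs{a}^2-\abs{b}^2)
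$$
is integrable on $\Omega_0$.

Here we use that $\theta$ is single-valued. Set $\theta_T=T\arctan(\theta/T)$ and
$$
W_T=Z_0\times\nabla\theta_T=\theta_T\curl Z_0-\curl(\theta_TZ_0).
$$
The curl does not contribute to $\int\nabla(\chi_j^2)\cdot W_T$. Since $\theta_T$ is bounded, \eqref{cut} shows that this integral tends to zero with $1/j$. Now $\dvg W_T=(1+\theta^2/T^2)^{-1}b\cdot\curl Z_0$, so \eqref{parts} yields
$$
\int\eta^2\dvg W_T+\int\nabla(\eta^2)\cdot W_T=0 .
$$
By dominated convergence as $T\to\infty$, the same identity holds for $Z_0\times b$. Using \eqref{parts} again, $\int\nabla(\chi_j^2)\cdot(Z_0\times b)\to0$. Finally, $\int\nabla(\chi_j^2)\cdot(a-Z_0\times b)\to0$ by \eqref{cut}.
\endproof

\begin{prop}\label{static}
The phase of $U$ is constant.
\end{prop}

\proof
Suppose $b$ does not vanish on a closed ball $\mathbb B\subset\Omega$. By Lemmas \ref{key} and \ref{noflux}, we can choose $j$ and $R$, then $D$, $\delta$ and $\lambda$, so that $\int_{\mathbb B}\QQ$ and $\int_A\rho$ are as small as we wish. By \eqref{est1}, $\int_{\mathbb B\backslash A}\psi e$ is then small. On the other hand, Lemma \ref{first} bounds $\int_{\mathbb B\backslash A}\psi\rho^2/e$ independently of these choices. By Cauchy-Schwarz, $\int_{\mathbb B\backslash A}\psi\rho$ is small. So there are gauges on $\mathbb B$ for which $\int_{\mathbb B}(\rho-2\rho_0)_+$ is arbitrarily small.

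For any gauge and any test vector field $\varphi$ supported in $\mathbb B$, we have
$$
2\int w^2b\cdot\varphi=\int w^2Z\cdot\curl\varphi .
$$
The left-hand side is therefore at most $2\rho_0\int w^2\abs{\curl\varphi}$ in absolute value. It does not depend on $\rho_0$, which is arbitrary. So $b=0$ on $\mathbb B$, a contradiction.
\endproof

\subsection{The classification.}

The following statement contains Theorem \ref{main}.

\begin{thm}
Let $(\Sigma,g,k,E,B)$ be an admissible initial data set with nonzero charge, achieving equality in Theorem \ref{thmGH}. Up to a duality rotation, its interior is a spacelike graph over $\rl^3\backslash C$ in the spacetime of a Majumdar-Papapetrou potential $(U,C)$, and $C$ is totally disconnected. If $\sigma_E=\sigma_B=0$, the measure $\mm$ is carried by $C$. If moreover $\Sigma$ has finitely many ends, then
$$
U=1+\sum_{i=1}^\ell\frac{m_i}{\abs{x-p_i}},\qquad m_i>0 .
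$$
Conversely, the slice $t=0$ associated with any Majumdar-Papapetrou potential with compactly supported measure is admissible and achieves equality.
\end{thm}

\proof
By Proposition \ref{static}, a duality rotation makes $U$ positive. Then $\omega$ is closed, hence exact on $\Omega$, and we absorb it into $t$. Formula \eqref{tod} becomes $\bg=U^{-2}dt^2-U^2dx^2$. By \eqref{der}, $\iota_KF=-dV$ and $\iota_K{*F}=0$, so $F=d(U^{-1})\wedge dt$. By Lemma \ref{dev}, the interior of the original slice is a graph in this spacetime and carries the original data.

The metric $U^2dx^2$ is complete, because it dominates the metric of the slice of Lemma \ref{nobdy}. The functions $1-\chi_j$ have compact support, equal $1$ near $C$, and their Dirichlet integrals tend to zero by \eqref{cut}. So $C$ has zero capacity. The function $U$ is positive and superharmonic outside $C$, so it extends as a superharmonic function on $\rl^3$. Since it tends to $1$, the Riesz decomposition gives $U=1+\int\abs{x-y}^{-1}d\mm(y)$ (see \cite{AG} for both facts). Lemma \ref{disc} shows that $C$ is totally disconnected.

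If the charge densities vanish, then $f=0$ and $U$ is harmonic outside $C$. The points of $C$ correspond to the boundary components and to the other ends of $\Sigma$. When these are finite in number, $\mm$ is a finite sum of point masses, and each point of $C$ has positive mass by completeness. The converse was checked in section 1.
\endproof

\begin{thebibliography}{GHHP}

\bibitem[AG]{AG} D. H. Armitage, S. J. Gardiner, \emph{Classical potential theory}, Springer, 2001.

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[BC]{BC} R. Bartnik, P. T. Chru\'sciel, \emph{Boundary value problems for Dirac-type equations}, J. Reine Angew. Math. 579 (2005), 13--73. Extended version with applications: arXiv:math/0307278.

\bibitem[CRT]{CRT} P. T. Chru\'sciel, H. S. Reall, P. Tod, \emph{On Israel-Wilson-Perj\'es black holes}, Class. Quantum Grav. 23 (2006), 2519--2540.

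\bibitem[Ev]{Ev} L. C. Evans, \emph{Some new PDE methods for weak KAM theory}, Calc. Var. Partial Differential Equations 17 (2003), 159--177.

\bibitem[FSW]{FSW} J. L. Friedman, K. Schleich, D. M. Witt, \emph{Topological censorship}, Phys. Rev. Lett. 71 (1993), 1486--1489.

\bibitem[Fu]{Fu} B. Fuglede, \emph{Extremal length and functional completion}, Acta Math. 98 (1957), 171--219.

\bibitem[GHHP]{GHHP} G. W. Gibbons, S. W. Hawking, G. T. Horowitz, M. J. Perry, \emph{Positive mass theorems for black holes}, Comm. Math. Phys. 88 (1983), 295--308.

\bibitem[GH]{GH} G. W. Gibbons, C. M. Hull, \emph{A Bogomolny bound for general relativity and solitons in $N=2$ supergravity}, Phys. Lett. B 109 (1982), 190--194.

\bibitem[HH]{HH} J. B. Hartle, S. W. Hawking, \emph{Solutions of the Einstein-Maxwell equations with many black holes}, Comm. Math. Phys. 26 (1972), 87--101.

\bibitem[Her]{Her} M. Herzlich, \emph{The positive mass theorem for black holes revisited}, J. Geom. Phys. 26 (1998), 97--111.

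\bibitem[HZ]{HZ} S. Hirsch, Y. Zhang, \emph{Classification of maximally charged black holes}, arXiv:2608.24843.

\bibitem[KW]{KW} M. Khuri, G. Weinstein, \emph{Rigidity in the positive mass theorem with charge}, J. Math. Phys. 54 (2013), 092501.

\bibitem[LU]{LU} O. A. Ladyzhenskaya, N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem[McC]{McC} S. McCormick, \emph{A conformal reduction for the X-ADM mass}, arXiv:2607.03629.

\bibitem[Min]{Min} V. Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. 656 (2011), 47--58.

\bibitem[ON]{ON} B. O'Neill, \emph{Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem[PR]{PR} R. Penrose, W. Rindler, \emph{Spinors and space-time}, vol. 1, Cambridge University Press, 1984.

\bibitem[Rau]{Rau} S. Raulot, \emph{Charged parallel spinors and applications to mass-charge inequalities}, arXiv:2607.05980.

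\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.

\bibitem[SW]{SW} D. Sudarsky, R. M. Wald, \emph{Mass formulas for stationary Einstein-Yang-Mills black holes and a simple proof of two staticity theorems}, Phys. Rev. D 47 (1993), R5209--R5213.

\bibitem[Tod]{Tod} K. P. Tod, \emph{All metrics admitting super-covariantly constant spinors}, Phys. Lett. B 121 (1983), 241--244.

\end{thebibliography}

\end{document}
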